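# The zeta function of the Teichmüller flow on $\mathcal H(2)$

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

We prove that the Ruelle zeta function of the Teichmüller flow on the stratum $\mathcal H(2)$ continues meromorphically to the whole complex plane. The same result follows for the moduli space of spheres with five punctures.

Recall that $\mathcal H(2)$ is the space of translation surfaces of genus two and area one with a single cone point. The Teichmüller flow is the action of $\mathrm{diag}(e^t,e^{-t})$. A primitive closed orbit $\gamma$ has length $\log\lambda_\gamma$, where $\lambda_\gamma$ is the dilatation of a pseudo-Anosov map $\varphi_\gamma$. For any stratum, and for the unit cotangent bundle of any moduli space, one forms
$$\zeta(s)=\prod_\gamma(1-\lambda_\gamma^{-s})^{-1}.$$
Following work of Veech [19] and Bufetov [4], the number of closed orbits of length at most $R$ was shown to be asymptotic to $e^{hR}/hR$ by Eskin–Mirzakhani [7], Eskin–Mirzakhani–Rafi [8] and Hamenstädt [12]. Here $h$ is the entropy, which is $4$ for $\mathcal H(2)$. Thus the product converges for $\mathrm{Re}\,s>h$.

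PROBLEM. *Does $\zeta(s)$ continue meromorphically to $\mathbf C$?*

For moduli spaces of dimension one the answer is yes, by Selberg's theory [17]; Mayer [13] gave a proof for the modular surface by transfer operators. The answer is also yes for smooth Anosov flows on compact manifolds [10], [6]. For general strata, the question of meromorphic extension is raised by Avila and Gouëzel in the introduction of [2]. Symbolic approaches through Rauzy–Veech induction are discussed in [14] and [1]. To our knowledge, continuation to $\mathbf C$ was not known for any stratum of genus at least two, nor for any moduli space of dimension at least two.

Let $\mathcal C\to\mathcal H(2)$ be a finite covering, with the lifted flow, and let $\psi$ be a polynomial representation of $\mathrm{GL}_4$. Write $\varphi_\gamma^*$ for the action on the first cohomology of the surface, and put
$$\zeta(s;\mathcal C,\psi)=\prod_{\gamma\subset\mathcal C}\det\bigl(1-\psi(\varphi_\gamma^*)\lambda_\gamma^{-s}\bigr)^{-1}.$$

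THEOREM 1.1. *The function $\zeta(s;\mathcal C,\psi)$ continues meromorphically to $\mathbf C$. In particular, so does the zeta function of $\mathcal H(2)$.*

THEOREM 1.2. *The product $\prod_\varphi(1-\lambda_\varphi^{-s})^{-1}$, taken over the primitive pseudo-Anosov conjugacy classes of the pure mapping class group of the five-punctured sphere, continues meromorphically to $\mathbf C$.*

The difficulty lies at infinity. Closed orbits outside a large compact set still have exponential growth rate about $h-1$; see [8]. A method which treats the ends as an error term therefore stops at $\mathrm{Re}\,s=h-1$. In the ends, a twist along a short curve and a continued fraction on the complementary torus run simultaneously, and neither contracts the ratio of the two scales. Such episodes can overlap in arbitrarily long chains.

We code the flow by the diagonal changes of Ferenczi–Zamboni [9] and Delecroix–Ulcigrai [5], always making twists first. (For the use of diagonal changes to list closed orbits, see [5] and [18].) In this order, the sum over twists has an asymptotic expansion in a single coordinate, and the torus moves leave that coordinate fixed. They can then be summed by Mayer's method. The complex domains that we use are pinched, and they are contracted only by a polynomially small amount near the pinch. This is enough for a trace class operator, because the expansion can be taken to any order.

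The domains are defined by cones, in the spirit of Birkhoff's method and its complex version [16]. To pass from Fredholm determinants to $\zeta$, we use Ruelle's trace formula [15] and the weighted alternating product over exterior powers used by Wan [20, Lemma 4.1 and Theorem 8.4]. The method does not cover larger strata, where two tori can evolve independently. The problem remains open there.

Section 2 gives the coding. Section 3 states the theorem on determinants from which our results follow. Sections 4 and 5 construct the domains and continue the transfer operator. Section 6 proves the theorem on determinants, and Section 7 gives explicit formulas for the two zeta functions.

## 2. Diagonal changes and closed orbits

A *quadrangulation* of $X\in\mathcal H(2)$ is a decomposition into quadrilaterals whose sides are saddle connections, alternately of positive and negative slope. The three upper half-planes at the cone point are called *bundles*. Bundle $i$ contains the bottom corner of exactly one quadrilateral $q_i$.

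Let $w_i^-,w_i^+\in\mathbf C$ be the bottom sides of $q_i$, with $\mathrm{Re}\,w_i^-<0<\mathrm{Re}\,w_i^+$. We call $|\mathrm{Re}\,w_i^\pm|$ the *widths* and $\mathrm{Im}\,w_i^\pm>0$ the *heights*. There are permutations $\alpha,\beta$ such that the top sides of $q_i$ are $w^+_{\alpha(i)}$ and $w^-_{\beta(i)}$. Its diagonal is
$$w_i=w_i^-+w^+_{\alpha(i)}=w_i^++w^-_{\beta(i)}.\tag{2.1}$$
Conversely, every solution of (2.1) with the stated signs defines a quadrangulated surface.

We use three facts from [5].

1. If $X$ has no horizontal or vertical saddle connection, it has a quadrangulation.
2. Suppose that $\mathrm{Re}\,w_i<0$ for all $i$ in a cycle of $\beta$. Replacing $w_i^-$ by $w_i$ and $\alpha(i)$ by $\alpha\beta(i)$ on this cycle gives another quadrangulation of $X$. The same holds with the signs reversed and $\alpha,\beta$ exchanged. These are the *moves*.
3. For $X$ as in 1, each side of a quadrangulation is a geometric best approximation. That is, it is the diagonal of an immersed rectangle, with horizontal and vertical sides, whose interior avoids the cone point.

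We call a move a *twist* if its cycle has length one, and *long* otherwise.

There is a single cone point exactly when $\alpha$ and $\beta$ do not commute. Up to a unique relabelling, this leaves three types. Two of them are as follows, where we have solved the real part of (2.1) in coordinates $(l,v,r,u)$.

| type | $\alpha$ | $\beta$ | $-\mathrm{Re}\,w_i^-$ | $\mathrm{Re}\,w_i^+$ | $\mathrm{Re}\,w_i$ |
|---|---|---|---|---|---|
| $0$ | $(12)$ | $(13)$ | $l,\ u,\ l$ | $r,\ r,\ v$ | $r-l,\ r-u,\ v-l$ |
| $+$ | $(132)$ | $(13)$ | $l-r,\ u,\ l-v$ | $r,\ r,\ v$ | $r+v-l,\ r-u,\ r+v-l$ |

Type $-$ is the mirror image of type $+$, and is given the coordinates of its mirror image. On type $0$, the mirror exchanges $(l,v)$ and $(r,u)$.

Our rule is to make a twist whenever one is available, and a long move otherwise. The resulting sequence is a *run*. A *state* is a quadrangulation of type $\pm$ with $u<r$. Its coordinates lie in the interior $D^\circ$ of
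$$D=\{(l,v,r,u):0\le v\le l,\ 0\le u\le r\le l\}.$$

Assume that there is no vertical saddle connection. In type $0$, the twists reduce $u$ modulo $r$ and $v$ modulo $l$. If $l>r$, the long move then gives a state of type $+$ with the same coordinates. If $l<r$, it gives a state of type $-$ with the two pairs exchanged. From a state $x'=(l',v',r',u')$ of type $+$, there are two cases.

* If $l'>r'+v'$, the move along $(13)$ gives type $0$ with coordinates $(l'-r'-v',v',r',u')$. The run continues as just described.
* If $l'<r'+v'$, we move along $\alpha$ and rename $1,2,3$ as $2,3,1$. This gives type $+$ with coordinates $(r',r'-u',r'+v'-l',l'-r')$. The twists then reduce the fourth coordinate modulo the third.

Let $x=(l,v,r,u)$ be the next state. Solving for $x'$ gives $x'=Yx$, where $Y$ is one of the *letters*
$$\begin{aligned}
A_nx&=((n+1)l+r+v,\ nl+v,\ r,\ u), &&n\ge0,\\
B_nx&=(l+(n+1)r+u,\ nr+u,\ l,\ v), &&n\ge0,\\
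C_nx&=(l+(n-1)r+u,\ nr+u,\ l,\ l-v), &&n\ge1.
\end{aligned}\tag{2.2}$$
The number of twists is $n$ for $A_n$ and $B_n$, and $n-1$ for $C_n$. The sign of the type changes exactly for $B_n$.

Conversely, if $x\in D^\circ$ and $Y$ is any letter, then $Yx\in D^\circ$ and the step from $Yx$ leads to $x$. Thus the sets $YD^\circ$ are disjoint, and $T(Yx)=x$ defines a map on their union.

LEMMA 2.1. *If $X$ has no horizontal or vertical saddle connection, then any two runs on $X$ eventually pass through the same states.*

*Proof.* By fact 3, the rectangle circumscribed about $q_i$ has no cone point inside, and it has one on each side. Such a maximal rectangle in bundle $i$ is determined by its height. So these rectangles form a chain, in which the left and right widths are nonincreasing. A diagonal change passes to the next rectangle of the chain.

Any one of its diagonal changes determines a move. Indeed, the move also replaces a specified top side of $q_i$. Only one change in the chain of that side's bundle replaces it, and we continue in this way around the cycle.

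Next we show that a run changes every bundle infinitely often. If a bundle is changed infinitely often, both of its sides are replaced infinitely often. Otherwise a vertical half-strip would avoid the cone point, contradicting minimality of the vertical flow. So if $q_i$ is never changed again, bundles $\alpha(i)$ and $\beta(i)$ are changed only finitely often. By transitivity the run would be finite, which it is not.

Hence both runs make every sufficiently late move. Choose a long move $\mu$ so late that, in both runs, the three rectangles just before $\mu$ are higher than all the initial rectangles. Let $Q$ and $Q'$ be the two quadrangulations just before $\mu$. They agree in the bundles involved in $\mu$, of which there are at least two.

Suppose that the remaining rectangle of $Q$ is lower than that of $Q'$. The move which changes it comes after $\mu$ in the first run and before $\mu$ in the second. So it involves no bundle of $\mu$, and is a twist available at $Q$. This contradicts our rule. By symmetry, $Q=Q'$. $\square$

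PROPOSITION 2.2. *Primitive closed orbits in $\mathcal H(2)$ correspond bijectively to periodic orbits of $T$ on pairs consisting of a ray in $D^\circ$ and a sign. If $M$ is the product of the letters along one period, then $M$ is conjugate to $\varphi_\gamma^*$ and has eigenvalue $\lambda_\gamma$ on the periodic ray.*

*Proof.* A surface on a closed orbit $\gamma$ has no horizontal or vertical saddle connection. Let $\varphi_\gamma$ have derivative $\mathrm{diag}(\lambda_\gamma,\lambda_\gamma^{-1})$, and let $(Q_n)$ be the states of a run. By Lemma 2.1, $\varphi_\gamma^{-1}Q_n=Q_{n+k}$ for some $k>0$ and all large $n$. This gives a periodic orbit of $T$ that is independent of the choices. The four coordinates are linear coordinates on $H^1(X,\mathbf R)$, so the product of the letters represents $\varphi_\gamma^*$.

Conversely, let $x\in D^\circ$ be periodic, with $Mx=\lambda x$. We have $\lambda>1$, because every letter increases $l$ on $D^\circ$. The moves of one period act on the solutions of (2.1) by a map conjugate to $M^{-1}$, which preserves the cone of nonnegative heights. Take an eigenvector in this cone.

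We claim that all six of its heights are positive. The height of $w_i^\pm$ never decreases along the run, and is periodic up to scaling. So if it vanishes once, it vanishes always. Every side is eventually replaced, because the widths tend to zero. By (2.1), a diagonal is at least as high as all four sides of its quadrilateral. Therefore, if one height in bundle $i$ vanishes, so does the other. Then the diagonal of $q_i$ has height zero, and so does one side in each of the bundles $\alpha(i)$ and $\beta(i)$. By transitivity all heights would vanish. The claim is proved.

We obtain a surface in $\mathcal H(2)$. Moves preserve area, so the heights are multiplied by $\lambda$ over one period, and the surface lies on a closed orbit. The dilatation of a pseudo-Anosov map of a translation surface is a simple eigenvalue on $H^1$. Thus the heights are unique up to scale, and the two constructions are inverse to each other. Each period on one side gives a period on the other, so the minimal periods correspond. $\square$

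For example, $C_2$ has characteristic polynomial $t^4-t^3-t^2-t+1$ and gives the dilatation $1.72208\ldots$.

The proposition extends to a finite covering $\mathcal C$. The quadrangulated surfaces of each type form a convex set, over which we trivialize $\mathcal C$. A move is defined on a convex subset, so it acts on the sheets by a fixed permutation. The monodromy along a closed orbit is the product of these permutations.

Each letter $Y$ therefore has a permutation matrix $\pi(Y)$, acting on the pairs (sign, sheet). Closed orbits in $\mathcal C$ correspond to periodic orbits of
$$(Yx,\pi(Y)i)\longmapsto(x,i),\tag{2.3}$$
with $x$ taken up to scale. Increasing $n$ in (2.2) inserts one more copy of the same twist. Hence $\pi(A_n)$, $\pi(B_n)$ and $\pi(C_n)$ are periodic in $n$.

## 3. Words, blocks and weights

A *word* is a product of letters. It is an integer matrix of determinant $\pm1$. Distinct words are distinct matrices, since the sets $YD^\circ$ are disjoint and every letter increases $l$. An *$A$-word* is a product, possibly empty, of letters $A_n$.

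We regard $l,v,r,u$ as linear forms on $\mathbf C^4$ and put
$$a_1=u,\quad a_2=l-v,\quad a_3=l-r,\quad a_4=v,$$
$$q=r+v,\quad m=l+u,\quad p=a_1+a_2+a_3.$$
These forms are nonnegative on $D$, and $p+r=l+a_1+a_2$. Their pullbacks $h\circ Y$ are as follows.

| $h$ | $A_n$ | $B_n$ | $C_n$ |
|---|---|---|---|
| $r$ | $r$ | $l$ | $l$ |
| $q$ | $q+nl$ | $m+nr$ | $m+nr$ |
| $l$ | $(n+1)l+q$ | $m+(n+1)r$ | $m+(n-1)r$ |
| $m$ | $m+q+nl$ | $m+q+nr$ | $p+nr$ |
| $p$ | $m+q+(n+1)l$ | $m+q+(n+1)r$ | $p+(n-1)r$ |
| $a_1$ | $a_1$ | $a_4$ | $a_2$ |
| $a_2$ | $l+r$ | $l+r$ | $a_3$ |
| $a_3$ | $a_4+(n+1)l$ | $a_1+(n+1)r$ | $a_1+(n-1)r$ |
| $a_4$ | $a_4+nl$ | $a_1+nr$ | $a_1+nr$ |

With $e=(1,1,0,0)$, $e'=(1,1,1,0)$ and $e''=(1,0,0,0)$, we also have
$$\begin{gathered}A_nz=A_0z+nl(z)e,\qquad B_nz=B_0z+nr(z)e,\qquad C_{n+2}z=C_2z+nr(z)e,\\ C_1^{3n}z=z+np(z)e',\qquad A_0^nz=z+nq(z)e''.\end{gathered}\tag{3.1}$$

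*Definition* 3.1. A *block* is a word $C_1^kYW$, where $W$ is an $A$-word and $Y$ is a letter other than $C_1$. We require $k\ge1$ if $Y$ is some $A_n$, and allow $k\ge0$ otherwise. Let $\mathcal B^j$ be the set of products of $j$ blocks.

A cyclic word which is neither an $A$-word nor a power of $C_1$ splits uniquely into blocks. To see this, read it from right to left, and cut after each letter $B_n$ or $C_n$ that is not followed by $C_1$.

*Definition* 3.2. A *weight* is a multiplicative map $\rho$ from words to complex square matrices with two properties. First, $\|\rho(M)\|\le C\|M\|^C$ for some $C$. Second, the sequences $\rho(A_n)$, $\rho(B_n)$, $\rho(C_{n+1})$, $\rho(A_0^n)$ and $\rho(C_1^n)$ are quasi-polynomial for $n\ge1$.

The maps $\pi$ and $\psi$ are weights. Tensor products and exterior powers of weights are weights.

THEOREM 3.3. *A nonempty product $M$ of blocks has a unique eigenray in $D$, and $r>0$ on it. Its eigenvalue $\lambda=\lambda_M$ exceeds $1$, and the other eigenvalues $\lambda_2,\lambda_3,\lambda_4$ have smaller modulus. For every weight $\rho$, the series in*
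$$\Delta(s,\rho)=\exp\Bigl(-\sum_{j\ge1}\frac1j\sum_{M\in\mathcal B^j}\frac{\mathrm{tr}\,\rho(M)\,\lambda^{-s}}{\prod_{i=2}^4(1-\lambda_i/\lambda)}\Bigr)$$
*converges absolutely for large $\mathrm{Re}\,s$, and $\Delta(s,\rho)$ continues meromorphically to $\mathbf C$.*

The proof occupies the next three sections.

## 4. Invariant cones and complex domains

Let $|h|$ be the Euclidean norm of a form, and let $x_0=(2,0,1,0)$. We call $r,q,l,m,p$ the *generators*. Their values at $x_0$ are $1,1,2,2,3$.

Let $H$ be the convex cone of forms $h_1+\sum c_ia_i$, where $h_1$ is a nonnegative combination of generators, $c_i\ge0$, and $\sum c_i\le h_1(x_0)$. Put
$$\mathcal Y=\{B_0,\ C_2\}\cup\{(n+1)^{-1}C_1A_n:n\ge0\}.$$
This is a bounded set of matrices.

LEMMA 4.1. *Pullback by any letter preserves $H$. There is $c_0>0$ such that $h\circ Y-c_0|h|\,l\in H$ for all $h\in H$ and $Y\in\mathcal Y$.*

*Proof.* By the table, a generator pulls back to a sum of generators, and its value at $x_0$ does not decrease. Each $a_i$ pulls back to at most one $a_j$ plus a nonnegative combination of $l$ and $r$. This proves the first assertion.

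Let $\Lambda$ be the sum of the coefficients of $h_1$, so that $|h|\le C\Lambda$. Under $Y=B_0$, $C_2$ or $C_1A_0$, the value of each generator at $x_0$ increases by at least $1$. Moreover, its pullback has a summand $k\in\{l,m,p+r\}$. In each case $k(x_0)\le4$, and $k-l$ is a sum of at most two of the $a_i$. Write
$$k=\tfrac56k+\tfrac16(k-l)+\tfrac16l.$$
Omitting the last term lowers the value of the generator part by at most $4/6$, and adds at most $2/6$ to the coefficients of the $a_i$. Thus $h\circ Y-\Lambda l/6\in H$.

Finally, $h\circ C_1A_n=h\circ C_1A_0+n\,h(C_1e)\,l$. Every generator equals $1$ at $C_1e=(1,0,1,0)$, so $h(C_1e)\ge\Lambda$. The lemma follows. $\square$

For a cone $\Gamma\subset H$ and $x\in D$, put
$$\mathcal N(\Gamma,\theta,x)=\{z\in\mathbf C^4:|h(z-x)|\le\theta h(x)\text{ for all }h\in\Gamma\}.$$
If $\Gamma'\circ M\subset\Gamma$, then $M$ maps $\mathcal N(\Gamma,\theta,x)$ into $\mathcal N(\Gamma',\theta,Mx)$. Fix $\varepsilon=1/20$.

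LEMMA 4.2. *Let $x,y'\in D$ with $l(x)=1$. Let $Y$ preserve $D$, and put $y=Yx+y'$. Suppose that $l\in\Gamma$, that $0<\delta<1$, and that $h\circ Y-\delta h(y)l\in\Gamma$ for all $h\in\Gamma'$. If $z\in\mathcal N(\Gamma,\varepsilon,x)$ and $|\omega-1|\le\varepsilon$, then*
$$Yz+\omega y'\in\mu\,\mathcal N(\Gamma',(1-\delta/2)\varepsilon,y),\qquad \mu=1+\delta(l(z)-1).$$

*Proof.* With $h'=h\circ Y-\delta h(y)l$, we have
$$h(Yz+\omega y'-\mu y)=h'(z-x)+(\omega-1)h(y').$$
The modulus is at most $\varepsilon(h'(x)+h(y'))=\varepsilon(1-\delta)h(y)$. Now divide by $|\mu|\ge1-\delta\varepsilon$. $\square$

We need two smaller cones. Let $H_\kappa=\{h:h-\kappa|h|l\in H\}$. Its members satisfy $h\ge\kappa|h|l$ on $D$. By Lemma 4.1, we can choose $\kappa>0$ so small that $H^+=H_{2\kappa}$ spans the space of forms and contains $l$, all $l\circ A_n$, and all
$$h\circ Y-tl\qquad(h\in H,\ Y\in\mathcal Y,\ 0\le t\le c_0|h|/2).\tag{4.1}$$

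Next, let $D'=\{x\in D:l\le v+2r\}$. The letters $B_n$ and $C_n$ map $D$ into $D'$, and $q\ge l/2$ on $D'$. Since words preserve $D$, every word satisfies $\|M\|\asymp|l\circ M|$. For an $A$-word $W$, the form $l\circ W$ is a nonnegative combination of $l$ and $q$. Hence
$$l(Wx)\asymp\|W\|\,l(x)\qquad(x\in D').\tag{4.2}$$
Consequently, for small $\kappa'>0$, the cone
$$H^\flat=\{h\in H:h\ge\kappa'|h|\,r\text{ on }D'\}$$
contains $r$, $q$, $l$ and $H_\kappa\circ W$ for every $A$-word $W$.

We identify the hyperplane $l=1$ with $\mathbf C^3$ and write $[z]=z/l(z)$. Define three sets, each consisting of the points $[z]$ with $z\in\mathcal N(\Gamma,\theta,x)$, $\theta<\varepsilon$ and $l(x)=1$:

* for $U$, take $\Gamma=H^\flat$ and $x\in D'$ with $r(x)>0$;
* for $V$, take $\Gamma=H^+$ and $x\in D$;
* for $V_0$, take $\Gamma=H^++\mathbf R_{\ge0}\,r$ and $x\in D$ with $r(x)>0$.

These sets are bounded and connected. They are open because, for each such $x$, the ratio $h(x)/|h|$ is bounded below on $\Gamma$ by a positive number. The function $r$ has no zero on $U$ or $V_0$. We have $e'\in U$ and $e\in\partial U$.

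Let $\Sigma=\{\tau\omega:\tau\ge0,\ |\omega-1|\le\varepsilon\}$.

LEMMA 4.3. *In (a) and (b), let $z$ range over the sets $\mathcal N(H^+,\varepsilon,x)$ with $x\in D$ and $l(x)=1$.*

(a) *For $Y\in\{B_0,C_2\}$ and $t\in\Sigma$, the point $w=[Yz+te]$ lies in $U$. Uniformly in $z$ and $t$,*
$$|w-e|\asymp|r(w)|\asymp(1+|t|)^{-1},\qquad \mathrm{dist}(w,\partial U)\ge c|r(w)|^2.$$

(b) *These points, the points $[A_nz]$, and $e$ form a compact set $Z_1$. For $w\in Z_1$ and $k\ge1$, we have $[C_1^kw]\in U$, $\mathrm{Re}\,l(C_1^kw)>0$ and $\mathrm{Re}\,p(w)>0$.*

(c) *Every $A$-word maps $U$ into $V_0$. The closure $Z_2$ of the union of all these images is a compact subset of $V$.*

*Proof.* (a) Write $t=\tau\omega$ and $y=Yx+\tau e$. Then $y\in D'$, $r(y)=1$ and $l(y)\asymp1+\tau$. By (4.1), Lemma 4.2 applies with $\Gamma=H^+$, $\Gamma'=H$ and $\delta=c/(1+\tau)$. Thus
$$\mu^{-1}(Yz+te)\in\mathcal N(H,(1-\delta/2)\varepsilon,y).\tag{4.3}$$
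For $h\in H^\flat$ we have $h(y)\ge\kappa'|h|$. So a ball of radius $c/(1+\tau)$ about this vector lies in $\mathcal N(H^\flat,(1-\delta/4)\varepsilon,y)$. Dividing by $l\asymp1+\tau$ gives the distance estimate. The other estimates hold because $Yz$ is bounded and $r(Yz+te)=l(z)$.

(b) The points tend uniformly to $e$ as $|t|$ or $n$ grows, so $Z_1$ is compact. By (4.1), the inclusion (4.3) also holds for $Y=(n+1)^{-1}C_1A_n$ and $t=0$. Further applications of $C_1$ preserve such an inclusion and keep $y$ in $D'\cap\{r>0\}$. The real points $C_1^ke$ lie in that set as well. Hence $[C_1^kw]\in U$.

The forms $p$ and $l$ lie in $H$ and are positive at the points $y$ concerned, while $l\circ A_n\in H^+$. So $p(w)=p(C_1w)$ and $l(C_1^kw)$ are nonzero, with arguments of size at most $3\arcsin\varepsilon$.

(c) The first assertion follows from $r\circ W=r$ and $H_\kappa\circ W\subset H^\flat$. The latter also places $Z_2$ in the compact set of points $[z]$ with $z\in\mathcal N(H_\kappa,\varepsilon,x)$, $x\in D$ and $l(x)=1$. This set lies in $V$ by Lemma 4.2, applied with $Y=1$, $y'=0$, $\Gamma=H_\kappa$, $\Gamma'=H_{2\kappa}$ and small $\delta$. $\square$

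## 5. Continuation of the transfer operator

Fix a weight $\rho$, and an integer $d$ larger than the degrees of its quasi-polynomials. Functions take values in row vectors. A function on the chart $l=1$ is extended by $f(z)=l(z)^{-s}f([z])$. All values of $l$ below have positive real part, and we use principal powers.

The transfer operator is
$$\mathcal L_sf(z)=\sum_{M\in\mathcal B^1}f(Mz)\rho(M),\qquad z\in U.$$
We evaluate it in three stages:
$$\Phi f(z)=\sum_{k\ge1}f(C_1^kz)\rho(C_1^k),$$
$$g(z)=\sum_{Y\in\{B_n,\,C_{n+2}\,:\,n\ge0\}}(f+\Phi f)(Yz)\rho(Y)+\sum_{n\ge0}(\Phi f)(A_nz)\rho(A_n),\tag{5.1}$$
$$\mathcal L_sf(z)=\sum_{A\text{-words }W}g(Wz)\rho(W).$$

A meromorphic family of bounded operators is *finitely meromorphic* if the coefficients of its principal parts have finite rank. We use three standard properties [11]. Products of such families are finitely meromorphic. If $K_s$ is such a family of compact operators on a connected domain, and $1-K_s$ is invertible somewhere, then $(1-K_s)^{-1}$ is finitely meromorphic. If $K_s$ is finitely meromorphic in the trace norm, then $\det(1-K_s)$ is meromorphic.

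The first lemma is Mayer's argument [13].

LEMMA 5.1. *Let $\Omega$ be an open subset of the chart containing a point $e_0$, and let $K$ be a compact subset of the chart. Let $P$ be a matrix and $y$ a linear form. Suppose that, for $w\in K$ and $n\ge0$,*
$$\mathrm{Re}\,l(Pw)>0,\qquad\mathrm{Re}\,y(w)>0,\qquad[Pw+ny(w)e_0]\in\Omega.$$
*Let $\rho_n$ be quasi-polynomial for large $n$. Then, for some neighborhood $K'$ of $K$, the sum $\sum_nF(Pw+ny(w)e_0)\rho_n$ continues to a finitely meromorphic family $H^\infty(\Omega)\to H^\infty(K')$ on $\mathbf C$.*

*Proof.* The points tend to $e_0$ at rate $O(1/n)$, uniformly near $K$. So the hypotheses persist on a neighborhood of $K$. Subtract from $F$ its Taylor polynomial of degree less than $J$ at $e_0$. The sum of the remainders converges for $\mathrm{Re}\,s>C-J$.

A monomial of degree $k$ contributes a polynomial in $w$ times $\sum_n(l(Pw)+ny(w))^{-s-k}\rho_n$. Up to finitely many terms, this is a finite combination of Hurwitz zeta functions. Only finitely many Taylor coefficients contribute to a given pole. Since $J$ is arbitrary, the lemma follows. $\square$

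By (3.1) and Lemma 4.3(b), this applies to $\Phi$, with $k$ split modulo $3$. We may take $K=Z_1$, $e_0=e'$, and $\Omega$ relatively compact in $U$. Thus $\Phi f$ is holomorphic on a fixed neighborhood of $Z_1$.

Put
$$U_0=\{w\in U:\mathrm{dist}(w,\partial U)>c_1|r(w)|^2\}.$$
Changing $t$ by at most $c_1$ in Lemma 4.3(a) moves $w$ by $O(c_1|r(w)|^2)$. We fix $c_1>0$ so small that these perturbed points lie in $U_0$ and in the domain of $\Phi f$, and so that $\Omega\subset U_0$.

Let $N\ge0$ be an integer and $U_1$ a neighborhood of $\overline U$. We consider functions
$$f=r^{-d}G+r^NF,\tag{5.2}$$
with $G$ holomorphic on $U_1$ and $F$ holomorphic on $U$. The pair is measured by
$$\|(G,F)\|_*=\sup_{U_1}|G|+\sup_{U_0}|r^{12}F|.$$

LEMMA 5.2. *For large $\mathrm{Re}\,s$, there is a decomposition $g=r^{-d}G_1+r^NF_1$ on $V_0$, with $(G_1,F_1)\in H^\infty(V)\oplus H^\infty(V_0)$ depending only on $f$. The map $(G,F)\mapsto(G_1,F_1)$ continues to a finitely meromorphic family for $\mathrm{Re}\,s>d+12-N$.*

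*Proof.* The last sum in (5.1) is covered by Lemma 5.1, with $K=\overline V$ and $e_0=e$. We put $r^d$ times this sum into $G_1$.

For the first sum, let $Y=B_0$ or $C_2$, let $w\in V$, and put
$$\gamma_j(t)=t^j(f+\Phi f)(Yw+te),\qquad0\le j<d.$$
After rescaling, Lemma 4.3(a) applies to all $t$ in a sector containing $\mathbf R_{\ge0}$. If $w\in V_0$, this sector also contains $r(w)$. The function $\gamma_j$ is holomorphic within a fixed distance of the sector.

Let $Q$ be a common period of the quasi-polynomials, and put $y=Qr(w)$. By (3.1), our sum is a combination, with constant matrix coefficients, of $\gamma_0(0)$ and of sums
$$r(w)^{-j}\sum_{n\ge0}\gamma_j((n+\nu)y),\qquad0\le\nu<1.$$
Take $J=N+d$, and let $\mathsf B_i$ be the Bernoulli polynomials. For large $\mathrm{Re}\,s$, the Euler–Maclaurin formula gives
$$\begin{aligned}y\sum_{n\ge0}\gamma_j((n+\nu)y)={}&\int_0^\infty\gamma_j(t)\,dt-\sum_{i=1}^J\frac{\mathsf B_i(\nu)}{i!}\,y^i\gamma_j^{(i-1)}(0)\\&-\frac{y^J}{J!}\int_0^{y\infty}\mathsf B_J(\{\nu-t/y\})\,\gamma_j^{(J)}(t)\,dt.\end{aligned}\tag{5.3}$$
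Here we have rotated the first integral onto the real axis inside the sector.

The first line on the right is holomorphic for $w\in V$. Multiplied by $Q^{-1}r^{d-j-1}$, it goes into $G_1$, as does $r^d\gamma_0(0)$. The last term, multiplied by $Q^{-1}r^{-N-j-1}$, goes into $F_1$. This defines the decomposition. Since $J\ge N+j+1$, it remains to continue the integrals, with bounds uniform in $w$.

Let $P$ be the Taylor polynomial of degree less than $J$ of $G+r^d\Phi f$ at $e$. Write $f+\Phi f=r^{-d}P+f_2$. At the points where this function is evaluated, the distance to $e$ is comparable to $|r|$. Hence $f_2=O(|r|^{N-12})$ there. By Cauchy's estimate on discs of fixed radius, the contribution of $f_2$ to any fixed derivative of $\gamma_j$ is
$$O\bigl((1+|t|)^{d+11-N-\mathrm{Re}\,s}\bigr).$$
This is integrable in the stated half-plane.

A monomial of $P$ of degree $k$ contributes $R(w)\,t^j(l(Yw)+t)^{d-k-s}$ to $\gamma_j$, where $R$ is a polynomial. Its $J$th derivative is $O((1+|t|)^{d-1-N-\mathrm{Re}\,s})$, which is again integrable. Its first integral in (5.3) is continued by
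$$\int_0^\infty t^j(L+t)^{-a}\,dt=\frac{j!\,L^{j+1-a}}{(a-1)\cdots(a-j-1)}.$$

Away from poles, all these bounds are locally uniform in $s$ and proportional to $\|(G,F)\|_*$. The poles come from Lemma 5.1 and from the finitely many coefficients of $P$, so they have finite rank. The functions $G_1$ and $F_1$ are holomorphic in $w$ for large $\mathrm{Re}\,s$, and they remain so under continuation. $\square$

LEMMA 5.3. *There is a bounded neighborhood $U^\sharp$ of $\overline U$ such that*
$$G_1\longmapsto\sum_{A\text{-words }W}l(Wz)^{d-s}G_1([Wz])\rho(W)$$
*continues to a finitely meromorphic family $H^\infty(V)\to H^\infty(U^\sharp)$ on $\mathbf C$.*

*Proof.* Every $A$-word is uniquely a product $S_j\cdots S_1A_0^{k_0}$, where each $S_i$ has the form $S=A_0^kA_n$ with $k\ge0$ and $n\ge1$. So our sum is $\Psi(1-\mathcal M)^{-1}G_1$, where $\Psi$ is the sum over powers of $A_0$ and $\mathcal M$ is the sum over the words $S$.

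In the coordinates $\xi=q/l$ and $\eta=(r,u)/l$, the word $S$ acts by
$$(\xi,\eta)\longmapsto\Bigl(\frac{\xi+n}{L},\frac\eta L\Bigr),\qquad L=(k+1)(\xi+n)+1.$$
On the half-plane $\mathrm{Re}\,\xi>-1/2$, we have $|L|\ge3/2$ and $|\partial_\xi(1/L)|\le1/2$. The first component maps this half-plane into the closed disc with diameter $[0,1]$. By the Schwarz–Pick lemma, it contracts the hyperbolic metric by a uniform factor.

It follows that, for small $b>0$, all the words $S$ uniformly contract the metric $d_{\rm hyp}(\xi,\xi')+b|\eta-\eta'|$ near $Z_2$. Note that $Z_2$ lies in $\mathrm{Re}\,\xi\ge0$, is invariant under every $A_n$, and contains $e$ and $e''$.

Let $O$ be a small neighborhood of $Z_2$ in this metric. By Lemma 4.3(c) we may assume $O\subset V$. All the words $S$ map $\overline O$ into one smaller neighborhood $O'\Subset O$ of $Z_2$.

Now apply Lemma 5.1 twice, with $s-d$ in place of $s$. First sum over $k$, on the compact set $\{e\}\cup\bigcup_{n\ge1}[A_n\overline O]$, where $\mathrm{Re}\,q>0$. Then sum over $n$, on $\overline O$. This shows that $\mathcal M$ is finitely meromorphic from $H^\infty(O')$ to $H^\infty(O)$. It is therefore compact on $H^\infty(O)$. Its norm tends to zero as $s\to+\infty$, because $|L|\ge3/2$. Hence $(1-\mathcal M)^{-1}$ is finitely meromorphic.

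Finally, $\mathrm{Re}\,q>0$ on $\overline U$, so Lemma 5.1 applies to $\Psi$ with $K=\overline U$. $\square$

COROLLARY 5.4. *For large $\mathrm{Re}\,s$ we have $\mathcal L_sf=r^{-d}G^\sharp+r^NF^\sharp$ on $U$. The map*
$$(G,F)\longmapsto(G^\sharp,F^\sharp)\in H^\infty(U^\sharp)\oplus H^\infty(U)$$
*is finitely meromorphic for $\mathrm{Re}\,s>C-N$, where $C$ does not depend on $N$.*

*Proof.* Since $r\circ W=r$, the term $r^{-d}G_1$ of $g$ gives $r^{-d}$ times the sum in Lemma 5.3. The other term gives
$$F^\sharp(z)=\sum_Wl(Wz)^{-s-N}F_1([Wz])\rho(W).$$
By (4.2), $|l(Wz)|\asymp\|W\|$ on $U$. The words are distinct integer matrices and $\rho$ has polynomial growth. So the sum converges uniformly when $\mathrm{Re}\,s+N>C$. $\square$

## 6. The determinant theorem

We now prove Theorem 3.3. Write $A^2$ for the space of square integrable holomorphic functions. Choose $U_1\Subset U^\sharp$ and put $\mathcal E=A^2(U^\sharp)\oplus A^2(U)$.

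LEMMA 6.1. *The norm $\|\cdot\|_*$ is bounded on $\mathcal E$. A linear map from $\mathcal E$ to $H^\infty(U^\sharp)\oplus H^\infty(U)$ which has norm $a$ with respect to $\|\cdot\|_*$ has trace norm $O(a)$ on $\mathcal E$.*

*Proof.* A bounded map from a Hilbert space into the bounded holomorphic functions on a bounded domain is Hilbert–Schmidt as a map into $A^2$. Indeed, its squared Hilbert–Schmidt norm is the integral of the squared norms of the evaluation functionals.

In $\mathbf C^3$, the mean value inequality gives $|F(w)|\le C\,\mathrm{dist}(w,\partial U)^{-3}\|F\|_2$. Define $U_0'$ like $U_0$, with $c_1/2$ in place of $c_1$, and choose $U_1\Subset U_1'\Subset U^\sharp$. The map
$$(G,F)\longmapsto(G,r^6F)\in A^2(U_1')\oplus A^2(U_0')$$
is bounded into the bounded functions. So it is Hilbert–Schmidt.

Every $w\in U_0$ is the center of a ball of radius $c|r(w)|^2$ in $U_0'$. A second use of the mean value inequality therefore bounds $\|(G,F)\|_*$ by the norm of this image. The given map thus factors through the closure of the image, and the second factor is also Hilbert–Schmidt. $\square$

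*Proof of Theorem* 3.3. By Corollary 5.4 and Lemma 6.1, the map $(G,F)\mapsto(G^\sharp,F^\sharp)$ defines a finitely meromorphic trace class family $K_{s,N}$ on $\mathcal E$. Hence $\det(1-K_{s,N})$ is meromorphic for $\mathrm{Re}\,s>C-N$. We must identify it with $\Delta(s,\rho)$ for large $\mathrm{Re}\,s$.

Let $M$ be a nonempty product of blocks. Its rightmost letter is not $C_1$. By the table, $l\circ M$ is a nonnegative combination of $r,q,l,m$ and $p+r$, each of which is at least $r$ on $D$. Its leftmost letter is some $B_n$ or $C_n$. Therefore
$$l(Mx)\ge c\|M\|r(x),\qquad l(Mx)\ge r(Mx)\ge l(x)\qquad(x\in D).\tag{6.1}$$
If $M$ is a single block and $z\in U$, then Lemma 4.3, (4.3) and (6.1) give
$$[Mz]\in U_0,\qquad|r([Mz])|\ge\frac c{|l(Mz)|},\qquad|l(Mz)|\ge c\max(1,\|M\||r(z)|).\tag{6.2}$$

In particular, every product of blocks maps $U$ into a compact subset of $U$. Such a holomorphic map has a unique fixed point, and this point is attracting. An eigenray in $D$ exists by Brouwer's theorem, and every such ray gives a point of $U$ by (6.1). So the eigenray is unique. The derivative at the fixed point has eigenvalues $\lambda_i/\lambda$, whence $|\lambda_i|<\lambda$. Since $|\det M|=1$, we get $\lambda>1$.

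Applying (6.1) to the eigenvector gives $\lambda^2\ge c\|M\|$. Also, $\prod_{i=2}^4(\lambda-\lambda_i)$ is a nonzero algebraic integer with at most four conjugates, each of modulus at most $(2\lambda)^3$. So its modulus is at least $(2\lambda)^{-9}$. These two bounds prove absolute convergence of the series for $\Delta$ when $\mathrm{Re}\,s$ is large.

To compute traces, choose an integer $b\ge d$ such that $\sum_{M\in\mathcal B^1}\|\rho(M)\|\|M\|^{-b}<\infty$. Put $\mathcal E'=r^{-b}A^2(U)$. For $f=r^{-b}F$ and $\mathrm{Re}\,s\ge2b+12$, the bounds (6.2) give
$$|f(Mz)|\le C_s\|M\|^{-b}|r(z)|^{-b}\sup_{U_0}|r^{12}F|.$$
By Lemma 6.1, the series defining $\mathcal L_s$ converges absolutely in the trace norm of $\mathcal E'$.

We use the following trace formula [15], [3]. Let $\phi$ map a bounded domain holomorphically into a compact subset, with fixed point $z_0$, and let $a$ be a bounded holomorphic matrix function. Then the operator $F\mapsto(F\circ\phi)\,a$ on $A^2$ has trace $\mathrm{tr}\,a(z_0)/\det(1-\phi'(z_0))$. The extra factor caused by $r^{-b}$ equals $1$ at the fixed point. Thus
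$$\mathrm{tr}_{\mathcal E'}\mathcal L_s^j=\sum_{M\in\mathcal B^j}\frac{\mathrm{tr}\,\rho(M)\,\lambda^{-s}}{\prod_{i=2}^4(1-\lambda_i/\lambda)}.$$
The usual exponential formula for $\det(1-t\mathcal L_s)$ holds for small $t$. By absolute convergence it persists up to $t=1$, so $\det(1-\mathcal L_s)=\Delta(s,\rho)$.

It remains to compare the two spaces. Let $\iota:\mathcal E\to\mathcal E'$ be the map (5.2). For large $\mathrm{Re}\,s$, the sums of Section 5 and the integrals in (5.3) converge absolutely for every $f\in\mathcal E'$, with no Taylor polynomial subtracted. They define a bounded map $\widehat K:\mathcal E'\to\mathcal E$ such that
$$K_{s,N}=\widehat K\iota,\qquad\mathcal L_s=\iota\widehat K.$$
These two trace class operators have the same nonzero eigenvalues, with multiplicities. So they have the same determinant. Since $N$ is arbitrary, the proof is complete. $\square$

## 7. Explicit formulas

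We first remove the words whose eigenray lies on $\partial D$. For a letter $Y$, define a $4\times4$ matrix by $\Pi(Y)_{ij}=1$ if $a_i\circ Y=a_j$, and $\Pi(Y)_{ij}=0$ otherwise. By the table, these are partial permutation matrices, and their multiplicative extension $\Pi$ is a weight.

LEMMA 7.1. *For a nonempty product $M$ of blocks, $\det(1-\Pi(M))$ equals $1$ if the eigenray of $M$ lies in $D^\circ$, and equals $0$ otherwise.*

*Proof.* Let $Mx=\lambda x$, with $0\ne x\in D$. If $\Pi(M)$ is not nilpotent, it has a cycle, and the determinant vanishes. In this case $a_i\circ M^k=a_i$ for some $i$ and some $k\ge1$. Since $\lambda>1$, we get $a_i(x)=0$.

If $\Pi(M)$ is nilpotent, the determinant is $1$. The form $r$ is positive at all the points obtained from $x$ by applying the letters of $M$ in turn. By the table, $a_i\circ Y$ is either some $a_j$, or is positive wherever $r>0$ on $D$. Nilpotence now shows that all the $a_i$ are positive at all these points. Finally, $r-u$ pulls back to $r-u$, $a_2$ and $a_4$ under $A_n$, $B_n$ and $C_n$, respectively. So it is positive as well, and $x\in D^\circ$. $\square$

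Let $\wedge^k$ denote the weight $M\mapsto\wedge^kM$. Together with Theorem 3.3, the following formula proves Theorem 1.1.

THEOREM 7.2. *For large $\mathrm{Re}\,s$,*
$$\zeta(s;\mathcal C,\psi)=\prod_{i=0}^4\prod_{k=1}^4\Delta\bigl(s+k,\ \pi\otimes\psi\otimes\wedge^i\Pi\otimes\wedge^k\bigr)^{(-1)^{i+k}k}.$$

*Proof.* Differentiating $\det(1-tM)$ at $t=1/\lambda$ gives
$$\sum_{k=1}^4(-1)^{k-1}k\,\mathrm{tr}(\wedge^kM)\lambda^{-k}=\prod_{i=2}^4(1-\lambda_i/\lambda).$$
Hence the logarithm of the right side of the formula is
$$\sum_{j\ge1}\frac1j\sum_{M\in\mathcal B^j}\det(1-\Pi(M))\,\mathrm{tr}\,\pi(M)\,\mathrm{tr}\,\psi(M)\,\lambda_M^{-s}.$$

An $A$-word preserves $r$, and a power of $C_1$ preserves $p$. So neither can be the word of a periodic ray in $D^\circ$. All other cyclic words split uniquely into blocks. By Lemma 7.1, the sum therefore equals
$$\sum_M\sum_{n\ge1}\frac1n\,\mathrm{tr}\,\pi(M^n)\,\mathrm{tr}\,\psi(M^n)\,\lambda_M^{-ns},$$
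where $M$ runs over the primitive cyclic words with an eigenray in $D^\circ$. These are the periodic orbits of $T$, and $\mathrm{tr}\,\pi(M^n)$ counts their lifts that are fixed by the corresponding iterate of (2.3). By Proposition 2.2 and its extension to $\mathcal C$, the sum is $\log\zeta(s;\mathcal C,\psi)$. $\square$

Let $\zeta_{0,n}(s)$ be the zeta function of the moduli space of spheres with $n$ labelled punctures. Thus $\zeta_{0,5}$ is the product in Theorem 1.2. For $n=4$ we have $\zeta_{0,4}(s)=Z(s/2+1)/Z(s/2)$, where $Z$ is the Selberg zeta function of $\Gamma(2)$. This is meromorphic on $\mathbf C$. So Theorem 1.2 follows from the next formula.

THEOREM 7.3. *Let $\mathcal C\to\mathcal H(2)$ be the covering obtained by labelling the five Weierstrass points other than the cone point. Then*
$$\zeta_{0,5}(s)=\zeta(s;\mathcal C,1)\left(\frac{\zeta_{0,4}(s-1)\,\zeta_{0,4}(s+1)}{\zeta_{0,4}(s)^4}\right)^5.$$

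*Proof.* A nonzero integrable quadratic differential on the five-punctured sphere has either five simple poles and one simple zero, or four simple poles and no zero. The orienting double cover identifies the first locus with $\mathcal C$, compatibly with the flow.

The second locus has five components, according to the puncture which is not a pole. Each consists of the flat spheres with four labelled poles and one marked regular point. Let $\gamma$ be a closed orbit for four punctures. The $n$th power of its pseudo-Anosov map is induced on $(\mathbf R^2/\mathbf Z^2)/\pm1$ by a matrix in $\Gamma(2)$ of trace $t=\lambda_\gamma^n+\lambda_\gamma^{-n}$.

On the torus, this matrix fixes $t-2$ points and negates $t+2$ points. Both sets contain the four points of order at most two. So the map on the sphere has $t-4$ regular fixed points. The zeta function of each component is therefore
$$\exp\sum_\gamma\sum_{n\ge1}\frac{\lambda_\gamma^n+\lambda_\gamma^{-n}-4}{n}\,\lambda_\gamma^{-ns},$$
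which is the quotient in the statement. $\square$
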